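\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{hyp}[theo]{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathfrak{n}}

\title[Weak error for exit times of SPDEs]{Weak error expansion and continuity correction for exit times of SPDEs under spectral Galerkin discretization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the stochastic heat equation on the circle, driven by multiplicative space-time white noise and killed when it leaves an interval, and its spectral Galerkin approximation with frequency cutoff $N$. For smooth test functions, the weak order is known to be twice the strong order. We prove that killing destroys this property, and we identify the error. It equals $\beta pN^{-1/2}+O(N^{-1/2-\delta})$, where $p$ is the sensitivity of the expectation to the position of the barriers, and $\beta,\delta>0$ are universal constants.

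Moving each barrier inwards by $\beta\sigma N^{-1/2}$, where $\sigma$ is the noise coefficient at that barrier, cancels the leading term. This gives a counterpart for SPDEs of the continuity corrections of Siegmund, Broadie--Glasserman--Kou and Gobet--Menozzi. The proof rests on a polynomial loss of memory for Gaussian fields conditioned to stay below a wall, which we derive from convexity and a parabolic Hardy inequality.
\end{abstract}

\maketitle

\section{Introduction}

Stochastic partial differential equations (SPDEs) are often simulated in order to find out when the solution first crosses a threshold, for instance in the study of metastability and rare events \cite{Barret,BGGR}. The weak error analysis of SPDEs, on the other hand, has been developed for smooth test functions. The aim of this article is to determine the error that a spatial discretization makes on exit times, and to show how its leading part can be removed.

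We focus on the equation
\begin{equation}\label{eq:SPDE}
du=\bigl(\partial_x^2u+f(u)\bigr)dt+\sigma(u)\,dW,\qquad u(0)=u_0,
\end{equation}
on $\T=\R/2\pi\mathbb Z$, where $\xi=\partial_tW$ is space-time white noise and $\sigma>0$. With $P_N$ the projection onto the Fourier modes $|j|\le N$, the spectral Galerkin approximation is
\begin{equation}\label{eq:Gal}
du_N=\bigl(\partial_x^2u_N+P_Nf(u_N)\bigr)dt+P_N\bigl(\sigma(u_N)\,dW\bigr),\qquad u_N(0)=P_Nu_0 .
\end{equation}
Let $\tau$, resp. $\tau_N$, be the first time at which $u$, resp. $u_N$, leaves an interval $(b,a)$ at some point of $\T$.

\medskip

We first review what is known. The strong error of \eqref{eq:Gal} in $L^2(\T)$ is of size $N^{-1/2}$. For smooth functions of $u(T)$, the weak error of standard schemes has twice the strong order. This has been proved by means of Kolmogorov equations \cite{Debussche,AL,BD} and of a mild It\^o formula \cite{CJK}. Br\'ehier, Hairer and Stuart \cite{BHS}, whose article is our starting point, proved it for functionals of the whole trajectory when the noise is additive. Their argument is a second-order Taylor expansion, so it requires $\mathcal C^2$ functionals and excludes maxima and exit times. Br\'ehier \cite{Brehier} showed that the doubling fails for the supremum of the error over all bounded Lipschitz test functions. For hitting times, convergence of a spatial discretization was proved in \cite{Barret}, and \cite{CHS} shows that discretization can change which sets are hit by linear systems. Densities for the maximum of the solution are studied in \cite{DP,KSTZ}. We know of no earlier identification of the weak error for exit times of an SPDE, even a linear one.

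The finite-dimensional theory is much more complete. Observing a diffusion with time step $h$ produces an error of order $h^{1/2}$ on exit probabilities \cite{Gobet}. The leading term involves a universal constant \cite{Siegmund,AGP}, and a shift of the boundary removes it \cite{BGK,GM}. These results use the Markov property in the parameter that is discretized, together with the overshoot of a random walk. Neither tool is available for the truncation of a two-parameter field in frequency. Outside the Markov setting, the structure of rough fractional Brownian motion at its maximum was recently studied by M\"onch \cite{Monch}, also by conditioning on a hard wall; see \cite{HN} for related persistence results.

\medskip

Our main result is Theorem~\ref{theo:main}. For every test function $\Phi$ in the class of \cite{BHS}, it gives
\begin{equation}\label{eq:intro}
\E\bigl[\Phi(u_N)\one_{\tau_N>T}\bigr]-\E\bigl[\Phi(u)\one_{\tau>T}\bigr]
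=\beta\,p_\Phi\,N^{-1/2}+O(N^{-1/2-\delta}).
\end{equation}
Here $p_\Phi$ is a derivative with respect to the barriers, and $p_1>0$. The constants $\beta>0$ and $\delta>0$ do not depend on $f,\sigma,u_0,a,b,T$ or $\Phi$. If $u_N$ is instead killed on leaving
\[
\bigl(b+\beta\sigma(b)N^{-1/2},\ a-\beta\sigma(a)N^{-1/2}\bigr),
\]
then the error is $O(N^{-1/2-\delta})$. The constant $\beta$ is the mean of a universal limit law for the error on the maximum, which is given in Theorem~\ref{theo:law}.

The idea of the proof is the following. We first rotate the noise, in the spirit of \cite{CMT}, so that $u_N$ is within $N^{-1+\epsilon}$ of $P_Nu$. A generalized coupling, of the type used in \cite{Hairer,KS}, then allows us to smooth the indicator of survival. This reduces \eqref{eq:intro} to computing the mean of $\max u-\max P_Nu$, given that $\max u$ is close to the barrier. That difference depends on $u$ only at distances of order $1/N$ from the maximizer, where the equation can be linearized as in \cite{FKM}. We choose a near-maximizer with the exponential weights of Dieker and Yakir \cite{DY}. Seen from this point, the solution is a Gaussian field, pinned at the origin and conditioned to stay below a wall, with boundary data that contain all the details of the model.

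The main step, Proposition~\ref{prop:memory}, shows that these boundary data are forgotten at a polynomial rate. The precision operator $-\partial_t^2+\partial_x^4$ has no maximum principle, so we cannot compare such fields by monotonicity. We use instead the Langevin coupling of Funaki and Spohn \cite{FS}, with a weighted energy estimate in the manner of Agmon. The wall contributes a term of favourable sign, and a Hardy inequality absorbs the weight.

\medskip

Section~\ref{sect:not} contains the assumptions and notation. Section~\ref{sect:wall} is devoted to Gaussian fields below a wall, and Section~\ref{sect:noise} to three perturbations of the noise. In Section~\ref{sect:local} we describe the solution near its extremum. The main theorems are stated, proved and discussed in Section~\ref{sect:weak}.

\section{Notation and assumptions}\label{sect:not}

\subsection{The coefficients and the barriers}

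\begin{hyp}\label{ass}
The barriers satisfy $-\infty\le b<a<\infty$, and $u_0\in\mathcal C^2(\T)$ takes values in $(b,a)$. The functions $f$ and $\sigma$ are of class $\mathcal C^2$ and bounded, with bounded derivatives, and $\sigma\ge\sigma_0>0$.
\end{hyp}

This assumption is in force throughout. For $b>-\infty$, the boundedness conditions are no real restriction; see Section~\ref{sect:comments}. Fix $T_0>0$ and $T\in(0,T_0]$. For $v\in\R$ and a continuous trajectory $w$, set
\[
g(v)=\max\Bigl\{\frac{v-a}{\sigma(a)},\frac{b-v}{\sigma(b)}\Bigr\},\qquad
G(w)=\max_{[0,T]\times\T}g(w),\qquad H(w)=G(P_Nw),
\]
omitting the second term in $g$ if $b=-\infty$. Fix $c>0$ with $g(u_0)\le-4c$. We have $\{\tau>T\}=\{G(u)<0\}$. For $\beta'\in\R$, the exit time with shifted barriers is
\[
\tau_N(\beta')=\inf\bigl\{t\ge0:\ \max_xg(u_N(t,x))\ge-\beta'N^{-1/2}\bigr\}.
\]

\subsection{The test functions}

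\begin{defi}
A test function $\Phi:\mathcal C([0,T],L^2(\T))\to\R$ is \emph{admissible} if it is bounded and $\mathcal C^2$, with bounded first and second Fr\'echet derivatives.
\end{defi}

Such a function is Lipschitz for the uniform norm on $[0,T]\times\T$. For any bounded $\Phi$ with this Lipschitz property, set
\[
\Lambda_\Phi(s)=\E\bigl[\Phi(u)\one_{G(u)<s}\bigr],\qquad p_\Phi=\Lambda_\Phi'(0).
\]
The derivative exists by Lemma~\ref{lem:density} below.

\subsection{Conventions and standard estimates}\label{sect:std}

Let $D=\partial_t-\partial_x^2$, let $p_t$ be the heat kernel on $\T$, and let $p_t^x=p_t(x-\cdot)$. For $y=(t,x)$ and $\rho>0$, we write
\[
|y|=(t^2+x^4)^{1/4},\qquad y/\rho=(t/\rho^2,x/\rho),\qquad Q_\rho=(-\rho^2,\rho^2)\times(-\rho,\rho).
\]
The $L^2$ norm in space or in space-time is $\|\cdot\|$, the uniform norm is $\|\cdot\|_\infty$, and the $L^q(\Omega)$ norm is $|\cdot|_q$. Processes are considered on $[0,T_0+1]$. Upper bounds are uniform in $T\le T_0$ and in the position of the boxes that we use.

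A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec\eta$, or $X=O_\prec(\eta)$, if for every $\epsilon>0$ we have $|X|\le N^\epsilon\eta$ w.o.p. For deterministic $X$, this means $|X|\le C_\epsilon N^\epsilon\eta$. A parameter is \emph{small} if it lies between two fixed negative powers of $N$. The variables that we estimate have all their moments bounded by powers of $N$. Thus, for small $\eta$, the relation $X\prec\eta$ is equivalent to $|X|_q\le C_{q,\epsilon}N^\epsilon\eta$ for all $q,\epsilon$.

We use three classical facts; see \cite{Walsh} for the underlying estimates.

\smallskip\noindent\emph{Regularity.} One has $|u(z)-u(z')|_q\le C_q|z-z'|^{1/2}$. Hence the parabolic H\"older norms of $u$ of order $\alpha<1/2$ have moments of all orders. The oscillation of $u$ on boxes of small size $\rho$ is therefore $O_\prec(\rho^{1/2})$, uniformly, and $g(u)\le-3c$ w.o.p.\ up to any small time. Since $P_N$ has norm $O(\log N)$ on $L^\infty(\T)$,
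\begin{equation}\label{eq:reg}
\|u-P_Nu\|_\infty\prec N^{-1/2},\qquad \sup_t\|P_Nu(t)\|_{\mathcal C^\alpha}\prec1\quad(\alpha<1/2).
\end{equation}

\noindent\emph{Stability.} Suppose that
\[
e(t,x)=e_0(t,x)+\int_0^t\langle p^x_{t-s},e_1(s)\rangle\,ds+\int_0^t\langle O_s(e_2(s)p^x_{t-s}),dW(s)\rangle,
\]
where $|e_1|+|e_2|\le C|e|$, the operators $O_s$ are orthogonal, and the integrands are predictable. The kernel may also be $P_Np^x$. Set $M(t)=\sup_x|e(t,x)|_q^2$, and define $M_0$ similarly from $e_0$. The Burkholder and Minkowski inequalities give
\begin{equation}\label{eq:gron}
M(t)\le CM_0(t)+C\int_0^t(t-s)^{-1/2}M(s)\,ds,
\end{equation}
to which Gronwall's lemma applies.

\smallskip\noindent\emph{Nets.} Suppose that $e(z)\prec\eta$ uniformly in $z$, with $\eta$ small, and that a H\"older norm of $e$ is $O_\prec(N^C)$. A union bound over a polynomial grid then gives $\|e\|_\infty\prec\eta$. All the error processes below satisfy this H\"older bound by Kolmogorov's criterion, and we pass from pointwise to uniform estimates without further comment.

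\section{Gaussian fields below a wall}\label{sect:wall}

In this section we introduce the local model for the solution near its maximum, and we prove that it forgets its boundary data.

\subsection{The pinned field}

Note that $\|Dh\|^2=\|\partial_th\|^2+\|\partial_x^2h\|^2$ for $h\in\mathcal C_c^\infty(\R^2)$.

\begin{lemme}\label{lem:hardy}
For all $h\in\mathcal C^\infty_c(\R^2)$,
\[
\sup_y\frac{|h(y)-h(0)|}{|y|^{1/2}}+\Bigl\|\frac{h-h(0)}{|y|^2}\Bigr\|+\Bigl\|\frac{\partial_xh}{|y|}\Bigr\|\le C\|Dh\|.
\]
\end{lemme}

\begin{proof}
Let $h=\sum_{i\in\mathbb Z}h_i$ be a Littlewood--Paley decomposition, with $h_i$ at parabolic frequency of order $2^i$. Set $a_i=\|Dh_i\|$, so that $\sum a_i^2\le C\|Dh\|^2$. Bernstein's inequalities give $\|\partial_xh_i\|\le C2^{-i}a_i$ and
\[
2^{i/2}\|h_i\|_\infty+2^{-i/2}\|\partial_xh_i\|_\infty+2^{-3i/2}\|\partial_th_i\|_\infty\le Ca_i .
\]
The shell $A_j=\{2^{-j}\le|y|<2^{1-j}\}$ has volume $C2^{-3j}$. Distinguishing the cases $i\le j$ and $i>j$, we get
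\[
2^{j/2}\sup_{A_j}|h_i-h_i(0)|+2^j\|\partial_xh_i\|_{L^2(A_j)}\le C2^{-|i-j|/2}a_i .
\]
Sum over $i$, and apply Young's inequality in $\ell^2(\mathbb Z)$.
\end{proof}

Let $\HH_R$ be the completion of $\mathcal C_c^\infty(Q_R)$ for the norm $\|Dh\|$. By Lemma~\ref{lem:hardy}, its elements are continuous, and $\HH^0_R=\{h\in\HH_R:h(0)=0\}$ is a closed subspace. Let $X_R$ be the centred Gaussian field with Cameron--Martin space $\HH_R^0$. By scaling, $N^{1/2}X_{R/N}(\cdot/N)$ has the law of $X_R$.

A function $w$ is \emph{locally in $\HH_R$} if $\chi w\in\HH_R$ for all $\chi\in\mathcal C^\infty_c(Q_R)$.

\begin{defi}
A \emph{background} is a function $m\in\mathcal C(\overline Q_R)$, locally in $\HH_R$, such that $m(0)=0$ and $\langle Dm,Dh\rangle=0$ for every $h\in\HH^0_R$ with compact support in $Q_R$.
\end{defi}

Backgrounds form a vector space. It contains the continuous functions on $\overline Q_R$ that vanish at $0$ and are smooth solutions of $Dm=0$ in $Q_R$.

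\begin{lemme}\label{lem:decomp}
Let $Q=z+Q_\rho\subset\R_+\times\T$, with $\rho<1$, have initial time $t_0$. Set
\begin{equation}\label{eq:Z}
Z(t,x)=\int_{t_0}^t\langle p^x_{t-s},dW(s)\rangle .
\end{equation}
There are a $\sigma$-field $\mathcal G$, which contains the noise outside $Q$, and a continuous field $X$, independent of $\mathcal G$, with the following properties. The field $X$ vanishes at $z$ and outside $Q$, and $X(z+\cdot)$ has the law of $X_\rho$. The field $Z-X$ is $\mathcal G$-measurable, and $(Z-X)(z+\cdot)-Z(z)$ is almost surely a background.
\end{lemme}

\begin{proof}
Translate $\HH_\rho$ to $Q$. Let $\Pi$ be the orthogonal projection of $L^2(\R_+\times\T)$ onto $D\HH_\rho^0$, and let $\mathcal G$ be generated by the variables $\xi(h)$ with $\Pi h=0$. Write \eqref{eq:Z} as $Z(y)=\xi(\mathsf p^y)$. Duhamel's formula reads $\langle\mathsf p^y,D\psi\rangle=\psi(y)$ for $\psi\in\HH_\rho$. Hence, if $(\psi_i)$ is an orthonormal basis of $\HH^0_\rho$,
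\[
X(y):=\xi(\Pi\mathsf p^y)=\sum_i\xi(D\psi_i)\psi_i(y).
\]
The increments of $X$ have smaller variances than those of $Z$, so $X$ has a continuous version. It remains to prove the last assertion.

Complete $(\psi_i)$ to an orthonormal basis of $\HH_\rho$ with one vector $\psi_*$. For $\psi\in\mathcal C^\infty_c(Q)$, both $Z$ and $X+\xi(D\psi_*)\psi_*$ give $\xi(D\psi)$ when integrated against $D^*D\psi$. Their difference thus solves $(-\partial_t^2+\partial_x^4)m=0$ in $Q$. It is smooth there, because semi-elliptic operators are hypoelliptic \cite[Section 11.1]{Hormander}. Since $\psi_*$ is orthogonal to $\HH^0_\rho$, the claim follows.
\end{proof}

\subsection{A weighted energy estimate}

Fix $\chi_0\in\mathcal C^\infty_c(Q_1)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $Q_{1/2}$. For $R\ge2$, set
\[
\chi(y)=\chi_0(y/R),\qquad \eta_0(y)=(1+|y|^4)^{-\gamma/4},\qquad \eta=\eta_0\chi^2.
\]

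\begin{lemme}\label{lem:coercive}
There are absolute constants $\gamma\in(0,1/2)$ and $C$ such that, if $w$ is bounded and locally in $\HH_R$, with $w(0)=0$, then
\[
\langle Dw,D(\eta^2w)\rangle\ge\tfrac14\|D(\eta w)\|^2-CR^{-1-2\gamma}\|w\|_\infty^2 .
\]
\end{lemme}

\begin{proof}
Put $h=\eta w$ and $v=\eta_0w\one_{Q_R}$, so that $h=\chi^2v$. On $\{\chi>0\}$, write $\eta=e^\vartheta$. Then
\[
e^{\mp\vartheta}D(e^{\pm\vartheta}h)=\bigl(Dh-\vartheta_x^2h\bigr)\pm\bigl(\vartheta_th-2\vartheta_xh_x-\vartheta_{xx}h\bigr).
\]
Both $Dh$ and $D(\eta^2w)$ vanish on $\{\chi=0\}$. Multiplying the two identities and integrating, we obtain
\begin{equation}\label{eq:identity}
\langle Dw,D(\eta^2w)\rangle=\|Dh-\vartheta_x^2h\|^2-\|\vartheta_th-2\vartheta_xh_x-\vartheta_{xx}h\|^2 .
\end{equation}
Moreover,
\[
|\vartheta_x|\le\frac{C\gamma}{|y|}+\frac C{R\chi},\qquad
\vartheta_x^2+|\vartheta_t|+|\vartheta_{xx}|\le\frac{C\gamma}{|y|^2}+\frac C{R^2\chi^2}.
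\]
Since $h(0)=0$ and $h_x/\chi=\chi v_x+2\chi_xv$, Lemma~\ref{lem:hardy} bounds the norm of each term in \eqref{eq:identity} that contains $\vartheta$ by
\[
C\gamma\|Dh\|+CR^{-1}\|\chi v_x\|+CR^{-2}\|v\| .
\]
Now integrate by parts in $\int\chi^2v_x^2$, and use $\chi^2v_{xx}=h_{xx}-4\chi\chi_xv_x-(\chi^2)_{xx}v$. This gives
\[
\|\chi v_x\|^2\le\|v\|\|Dh\|+CR^{-1}\|v\|\|\chi v_x\|+CR^{-2}\|v\|^2,
\]
and hence $R^{-1}\|\chi v_x\|\le\gamma\|Dh\|+C_\gamma R^{-2}\|v\|$. For $\gamma$ small enough, \eqref{eq:identity} is therefore at least $\frac14\|Dh\|^2-CR^{-4}\|v\|^2$. Finally, $\|v\|^2\le CR^{3-2\gamma}\|w\|_\infty^2$.
\end{proof}

The exponent $\gamma$ is fixed from now on.

\subsection{Loss of memory}

Let $L>0$, and let $m$ be a background such that $\PP(m+X_R\le L\text{ on }Q_R)>0$. Denote by $\mu_m$ the law of $m+X_R$ conditioned on this event, and set $\mathcal E(m)=\int\|\phi\|_\infty^2\,\mu_m(d\phi)$.

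\begin{propo}\label{prop:memory}
There is an absolute constant $C$ such that, for any two such backgrounds $m,m'$, any $1\le K\le R/2$, and any Lipschitz function $F$ on $\mathcal C(\overline Q_K)$,
\[
|\mu_m(F)-\mu_{m'}(F)|\le C\,\mathrm{Lip}(F)\,(K/R)^{1/2+\gamma}\bigl(\mathcal E(m)+\mathcal E(m')\bigr)^{1/2}.
\]
\end{propo}

\begin{proof}
Let $\mathcal A$ be the self-adjoint operator on $L^2(Q_R)$ associated with the closed form $\|Dh\|^2$ on $\HH^0_R$. Its inverse is the covariance of $X_R$, and so is of trace class. For $j\ge1$, let $\mu_m^j$ be the law of $m+X_R$ reweighted by $\exp(-\frac j2\int(\phi-L)_+^2)$ and normalized. With $B$ a cylindrical Wiener process on $L^2(Q_R)$, consider
\[
dX=-\bigl(\mathcal AX+j(m+X-L)_+\bigr)ds+\sqrt2\,dB(s).
\]
This is a strictly dissipative gradient system with Lipschitz nonlinearity. It has a unique stationary solution, obtained by starting from $s=-\infty$, and $\phi(s)=m+X(s)$ then has law $\mu^j_m$ \cite[Sections 6.3 and 8.6]{DPZ}. Define $X'$ and $\phi'$ in the same way from $m'$, with the same $B$. The pair $(\phi,\phi')$ is stationary.

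The difference $X-X'$ solves
\[
\partial_s(X-X')=-\mathcal A(X-X')-j\bigl[(\phi-L)_+-(\phi'-L)_+\bigr].
\]
The forcing is square integrable, so $X-X'$ is a variational solution and belongs to $L^2(\Omega\times[0,1];\HH^0_R)$. Let $w=\phi-\phi'$. The function $\eta^2w$ lies in $\HH^0_R$ and has compact support, so we may test the equation with it. Since $m-m'$ is a background and the positive part is nondecreasing, we find
\[
\tfrac12\tfrac d{ds}\|\eta w\|^2\le-\langle Dw,D(\eta^2w)\rangle .
\]
Integrate over $[0,1]$ and take expectations. The left-hand side vanishes by stationarity, and Lemma~\ref{lem:coercive} yields
\[
\E\int_0^1\|D(\eta w)\|^2ds\le CR^{-1-2\gamma}\,\E\|w(0)\|_\infty^2 ,
\]
where $w(0)$ is the field at time $s=0$. On $Q_K$ we have $\eta\ge K^{-\gamma}/C$. By Lemma~\ref{lem:hardy}, $\sup_{Q_K}|w|\le CK^{1/2+\gamma}\|D(\eta w)\|$. This proves the estimate for $\mu^j_m$ and $\mu^j_{m'}$, uniformly in $j$. As $j\to\infty$, the weights decrease to the indicator of $\{\phi\le L\}$, and dominated convergence concludes the proof.
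\end{proof}

\section{Perturbations of the noise}\label{sect:noise}

We now return to the nonlinear equation. A rotation of the noise relates $u_N$ to $P_Nu$. A global shift moves the solution towards the barriers, and a local shift does so inside a single box.

\subsection{Rotation}

\begin{propo}\label{prop:rot}
The processes $u$ and $u_N$ can be realized on one probability space in such a way that
\begin{enumerate}
\item[(i)] $\|u_N-P_Nu\|_\infty\prec N^{-1}$;
\item[(ii)] $\E[(\Phi(u)-\Phi(u_N))\,\Xi(u_N)]\prec N^{-1}$ for admissible $\Phi$, uniformly over measurable $\Xi$ with $|\Xi|\le1$.
\end{enumerate}
If $\sigma$ is constant, the two processes are driven by the same noise.
\end{propo}

\begin{proof}
Let $v=P_Nu$, $v^\perp=u-v$ and $\Pi=P_{\lfloor N/2\rfloor}$. Identify functions with multiplication operators, and set
\[
Y=\sigma'(v)v^\perp/\sigma(v),\qquad O=\exp(\Pi Y-Y\Pi).
\]
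The operator $O$ is orthogonal and predictable. Hence $W'=\int O\,dW$ is a cylindrical Wiener process, and we let $u_N$ solve \eqref{eq:Gal} with $W'$. If $\sigma$ is constant, then $O=I$.

(i) With $k=P_Np^x_{t-s}$, we have
\[
(u_N-v)(t,x)=\int_0^t\langle k,f(u_N)-f(u)\rangle\,ds+\int_0^t\langle O^*\sigma(u_N)k-\sigma(u)k,dW\rangle .
\]
By \eqref{eq:gron}, it suffices to show that the right-hand side is $O_\prec(N^{-1})$ when $u_N$ is replaced by $v$. Expanding $O^*$ and $\sigma(u)$ to first order gives
\[
O^*\sigma(v)k-\sigma(u)k=-Y(I-\Pi)\bigl(\sigma(v)k\bigr)-\Pi\bigl(v^\perp\sigma'(v)k\bigr)+\mathrm{Rem},
\]
with $\|\mathrm{Rem}\|\le C\|v^\perp\|_\infty^2\|k\|$. Since $v^\perp$ only has frequencies larger than $N$, we have $\Pi(v^\perp h)=\Pi(v^\perp(I-\Pi)h)$ for every $h$. In the same way,
\[
\langle k,f(u)-f(v)\rangle=\langle(I-\Pi)(f'(v)k),v^\perp\rangle+O(\|v^\perp\|_\infty^2\|k\|).
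\]
For $\alpha<\alpha'<1/2$, one has $\|(I-\Pi)(hk)\|\le CN^{-\alpha}\|h\|_{\mathcal C^{\alpha'}}\|k\|_{H^\alpha}$. Moreover, $\int_0^t\|k\|_{H^\alpha}^2ds$ is bounded uniformly in $N$. Together with \eqref{eq:reg}, and since $\alpha<1/2$ is arbitrary, this proves (i).

(ii) In this part, norms of processes are taken in $\mathcal C([0,T],L^2)$. Set $S_t=e^{t\partial_x^2}(I-P_N)$. The time integral of its squared Hilbert--Schmidt norm is $O(1/N)$. The operator norm of $\sigma(u)-\sigma(u_N)O$ is $O_\prec(N^{-1/2})$. The initial condition and the drift contribute $O(N^{-2})$ to $v^\perp$. Therefore
\[
v^\perp(t)=\int_0^tS_{t-s}\sigma(u_N)\,dW'+O_\prec(N^{-1}).
\]
Let $E$ be the orthogonal projection onto $\sigma(u_N)P_NL^2$, and let $e_j$ be the Fourier basis. For $|j|>N$,
\[
\|E\sigma(u_N)e_j\|\le\sigma_0^{-1}\|P_N(\sigma(u_N)^2e_j)\|\le C(|j|-N)^{-\alpha}\|\sigma(u_N)^2\|_{H^\alpha}.
\]
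The last norm is $O_\prec(1)$, by (i), \eqref{eq:reg} and Bernstein's inequality. Since $\sum_{j>N}j^{-2}(j-N)^{-2\alpha}\le CN^{-1-2\alpha}$, the contribution of $E\,dW'$ to the stochastic integral is $O_\prec(N^{-1})$. Thus
\[
u=u_N+\varrho+O_\prec(N^{-1}),\qquad \varrho(t)=\int_0^tS_{t-s}\sigma(u_N)(I-E)\,dW',\qquad\varrho\prec N^{-1/2}.
\]
Now $W''=\int(2E-I)\,dW'$ is a cylindrical Wiener process. Since $P_N\sigma(u_N)E=P_N\sigma(u_N)$, the process $u_N$ also solves \eqref{eq:Gal} with $W''$. By uniqueness, $(u_N,W')$ and $(u_N,W'')$ have the same law. Hence so do $(u_N,\varrho)$ and $(u_N,-\varrho)$. As in \cite{BHS}, the first-order term in the Taylor expansion of $\Phi$ at $u_N$ then has zero expectation, here against $\Xi(u_N)$. The remainder is $O_\prec(N^{-1})$.
\end{proof}

\subsection{Global shifts}

Choose a smooth bounded function $\nn$ that vanishes on the range of $u_0$. We require that it equal $\sigma(a)$ on the upper component of $\{g\ge-3c\}$, and $-\sigma(b)$ on the lower one. Then $g(v+\theta\nn(v))=g(v)+\theta$ whenever $g(v)\ge-2c$ and $|\theta|\le c$.

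\begin{lemme}\label{lem:global}
Let $\eta$, $1/\lambda$ and $\eta\lambda^{3/4}$ be small, with $\lambda\le N^2$, and let $|\theta|\le\eta$. There is a process $v$ such that, for $J\in\{G,H\}$,
\begin{equation}\label{eq:equiv}
\|v-u\|_\infty+|J(v)-J(u)|\prec\eta,\qquad
\bigl(J(v)-J(u)-\theta\bigr)\one_{J(u)\ge-c}\prec\eta\lambda^{-1/4}.
\end{equation}
Moreover, for every $q$, and uniformly over measurable $\Xi$ with $|\Xi|\le1$,
\begin{equation}\label{eq:girs}
\E\,\Xi(u)-\E\,\Xi(v)\prec\eta\lambda^{3/4}\,\E|\Xi(v)|+N^{-q}.
\end{equation}
\end{lemme}

\begin{proof}
Let $v$ solve \eqref{eq:SPDE} with the additional drift $\lambda(u+\theta\nn(u)-v)$. The difference $e=v-u$ starts from $0$ and satisfies
\[
(D+\lambda)e=\lambda\theta\nn(u)+f(v)-f(u)+(\sigma(v)-\sigma(u))\xi .
\]
We have $\int_0^\infty e^{-2\lambda s}\|p_s\|^2ds\le C\lambda^{-1/2}$. So, in the mild formulation, the terms involving $f$ and $\sigma$ have $L^q$ norm at most $C\lambda^{-1/4}\sup_z|e(z)|_q$. For large $N$, this gives $\sup_z|e(z)|_q\le C\eta$.

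Since $\nn(u_0)=0$, extending $\nn(u)$ by zero to negative times preserves its $1/2$-H\"older regularity in $L^q$. The probability kernel $\lambda e^{-\lambda s}p_s(x)$ has parabolic scale $\lambda^{-1/2}$. Convolution with it therefore changes $\nn(u)$ by $O(\lambda^{-1/4})$ in $L^q$. We conclude that
\begin{equation}\label{eq:nudge}
\|v-u-\theta\nn(u)\|_\infty\prec\eta\lambda^{-1/4}.
\end{equation}
This implies \eqref{eq:equiv} for $G$. For $H$, we use in addition that $\|P_N\nn(u)-\nn(P_Nu)\|_\infty\prec N^{-1/2}$.

By \eqref{eq:nudge}, the additional drift divided by $\sigma(v)$ is $O_\prec(\eta\lambda^{3/4})$, uniformly. Switch the drift off when this ratio first reaches $N^\epsilon\eta\lambda^{3/4}$. The resulting process equals $v$ w.o.p. By Girsanov's theorem, it has the law of $u$ under a measure whose density is $1+O(N^\epsilon\eta\lambda^{3/4})$ in every $L^q$. This proves \eqref{eq:girs}.
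\end{proof}

\begin{lemme}\label{lem:anti}
Let $J,J'\in\{G,H\}$ and $|s|,|s'|\le c/2$. For every small $\eta$,
\begin{equation}\label{eq:anti}
\PP(|J(u)-s|\le\eta)\prec\eta .
\end{equation}
Let $\Phi$ be bounded and Lipschitz for the uniform norm, and set
\[
\Delta(\theta)=\E\bigl[\Phi(u)(\one_{J(u)<s+\theta}-\one_{J'(u)<s'+\theta})\bigr].
\]
For $\eta,\lambda,\theta$ as in Lemma~\ref{lem:global},
\begin{equation}\label{eq:transl}
\Delta(\theta)-\Delta(0)\prec\eta\lambda^{-1/4}+\eta\lambda^{3/4}\,\PP\bigl(\one_{J(u)<s}\ne\one_{J'(u)<s'}\bigr).
\end{equation}
\end{lemme}

\begin{proof}
Apply Lemma~\ref{lem:global} with $\theta=3\eta$ and $\lambda=N^\epsilon$. Then, w.o.p., $J(u)\ge s-\eta$ implies $J(v)>s+\eta$. By \eqref{eq:girs},
\[
\PP(J(u)\ge s-\eta)\le\PP(J(u)>s+\eta)+CN^{2\epsilon}\eta,
\]
which is \eqref{eq:anti}. Next, apply \eqref{eq:girs} to the functional inside $\Delta(\theta)$. By \eqref{eq:equiv} and \eqref{eq:anti}, we have $\one_{J(v)<s+\theta}=\one_{J(u)<s}$ outside an event of probability $O_\prec(\eta\lambda^{-1/4})$. The same holds for $J'$ and $s'$. Since $\Phi(v)-\Phi(u)\prec\eta$, we obtain \eqref{eq:transl}.
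\end{proof}

\begin{lemme}\label{lem:density}
Near $0$, the function $\Lambda_\Phi$ is differentiable, and its derivative is $1/5$-H\"older continuous. For $\Phi=1$ and every $T>0$, one has $p_1>0$.
\end{lemme}

\begin{proof}
Given $\eta>0$ close to $0$, take $N=\lambda=\lceil1/\eta\rceil$, $J=J'=G$, $s=s'+\eta$ and $\theta=\eta$. By Lemma~\ref{lem:anti}, $\Lambda_\Phi$ is continuous and its second differences of step $\eta$ are $O(\eta^{6/5})$. This is the classical characterization of $\mathcal C^{1,1/5}$.

We next show that $\PP(G(u)<0)>0$. Add the drift $\lambda(u_0-v)$ to the equation. As in the proof of Lemma~\ref{lem:global}, the solution $v$ tends to $u_0$ uniformly, in probability, as $\lambda\to\infty$. The added drift is bounded until $\|v-u_0\|_\infty$ reaches $1$, so Girsanov's theorem proves the claim.

Let $u^\theta$ be the solution driven by $\xi+\theta$. The spatial mean of $u^\theta(T)$ tends to $+\infty$ in probability as $\theta\to\infty$. We can thus fix $\Theta$ such that $A=\{G(u)<0,\ G(u^\Theta)>1\}$ has positive probability. By \eqref{eq:gron}, $\sup_z|u^\theta(z)-u^{\theta'}(z)|_q\le C|\theta-\theta'|$ on $[0,\Theta]$.

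Divide $[0,\Theta]$ into $\lceil\eta^{-1-\epsilon}\rceil$ equal steps, with endpoints $\theta_i$. W.o.p., the increments of $G(u^{\theta_i})$ are all smaller than $\eta$. On $A$, one of these values then lies in $[0,\eta)$. The Cameron--Martin theorem and H\"older's inequality give
\[
\tfrac12\PP(A)\le\sum_i\PP\bigl(0\le G(u^{\theta_i})<\eta\bigr)\le C\eta^{-1-\epsilon}\,\PP\bigl(0\le G(u)<\eta\bigr)^{1-\epsilon}.
\]
If $p_1=0$, the last probability is $O(\eta^{6/5})$. For small $\epsilon$, this is a contradiction as $\eta\to0$.
\end{proof}

\subsection{Local shifts}

Consider a box $z+Q_\rho\subset\R_+\times\T$, with $\rho$ small and time interval $(t_0,t_1)$. Define $\tilde u$ as follows. It equals $u$ up to time $t_0$. On $[t_0,t_1]$, with $Z$ as in \eqref{eq:Z},
\begin{equation}\label{eq:tilde}
\tilde u(t,x)=\langle p^x_{t-t_0},u(t_0)\rangle+\sigma(u(t_0,x))Z(t,x).
\end{equation}
After $t_1$, it solves \eqref{eq:SPDE} starting from $\tilde u(t_1)$.

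\begin{lemme}\label{lem:lin}
One has $\|u-\tilde u\|_\infty\prec\rho$.
\end{lemme}

\begin{proof}
On $[t_0,t_1]$, the drift contributes $O(\rho^2)$ to the difference. The squared $L^q$ norm of the stochastic part is at most $C\int_0^{2\rho^2}\int p_s(x)^2(\rho+|x|)\,dx\,ds\le C\rho^2$. After $t_1$, apply \eqref{eq:gron}.
\end{proof}

Let $B=z+Q_\rho$ and $B'=z+Q_{2\rho}$, and let $t_0$ be the initial time of $B'$. Choose $\psi\in\mathcal C^\infty_c(B')$ with $0\le\psi\le1$, $\psi=1$ on $B$ and $\|D\psi\|\le C\rho^{-1/2}$. Let $u^{B,\theta}$ be the solution driven by $\xi+\theta D\psi$.

\begin{lemme}\label{lem:local}
Fix $\epsilon>0$, and let $|\theta|\le N^{-\epsilon}\rho^{1/2}$. Then
\[
\|u^{B,\theta}-u-\theta\sigma(u(t_0,\cdot))\psi\|_\infty\prec\rho .
\]
Moreover, $\PP(u^{B,\theta}\in E)\le2\PP(u\in E)$ up to a negligible error, uniformly over Borel sets $E$.
\end{lemme}

\begin{proof}
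The Cameron--Martin density of the shift has bounded moments, and is at most $2$ w.o.p. This proves the second claim. It also shows that Lemma~\ref{lem:lin}, for the box $B'$, holds for the shifted noise. The shift adds $\theta\psi$ to $Z$, and hence adds exactly $\theta\sigma(u(t_0,\cdot))\psi$ to $\tilde u$.
\end{proof}

For small $\rho$, we denote by $\mathcal B_\rho$ a regular grid of such boxes $B$ that covers $[4\rho^2,T+\frac12]\times\T$. The boxes $B'$ have bounded overlap. Times before $4\rho^2$ will play no role, since $g(u)\le-3c$ there w.o.p.

\section{The solution near its extremum}\label{sect:local}

Let $n$ be a power of $2$, and let $n\le N\le2n$. We use the parameters
\begin{gather*}
R=n^{1/100},\qquad K=R^{\gamma/5},\qquad L=K^{1/10},\\
r=R/N,\qquad\ell=LN^{-1/2},\qquad S=N^{-7/16}.
\end{gather*}
Note that $\ell\ll r^{1/2}\ll S$. In this section, $G$ and $H$ stand for $G(u)$ and $H(u)$. Set
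\[
U=N^{1/2}(g(u)-G),\qquad\NN=\{z\in[0,T]\times\T:U(z)\ge-3L\},\qquad\DD=[r^2,T-r^2]\times\T .
\]

\subsection{Localization of the near-maximizers}

We first show that $\NN$ is typically a single cluster, which lies away from the final time. Let $\TT$ be the number of boxes $B\in\mathcal B_{K/(4N)}$ such that $\NN$ meets $B$ and $\NN\not\subset B'$. By bounded overlap, $\NN$ meets at most $C+\TT$ boxes of this grid.

\begin{lemme}\label{lem:twin}
One has $\E[\TT\one_{|G|\le3S}]\prec SLK^{-1/2}$.
\end{lemme}

\begin{proof}
Let $A_B^+$ be the event that $|G|\le3S$, that $B$ is counted in $\TT$, and that $u$ is close to the upper barrier at a point of $\NN\cap B$. The lower barrier is treated in the same way, with shifts of the opposite sign. Let $\Gamma_B(w)$ be the supremum of $g(w)$ inside $B'$ minus its supremum outside $B'$, both taken within $[0,T]\times\T$.

On $A^+_B$, both suprema for $u$ lie in $[G-3\ell,G]$, and $\sigma(u(t_0,\cdot))=\sigma(a)+O_\prec(S)$ on the support of $\psi$. Apply Lemma~\ref{lem:local} with $\theta=10i\ell$, for $1\le i\le I$, where $I$ is of order $N^{-\epsilon}K^{1/2}/L$. W.o.p., on $A^+_B$, the path $u^{B,\theta}$ belongs to
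\[
E_{B,i}=\{w:\ |G(w)|\le4S,\ |\Gamma_B(w)-10i\ell|\le4\ell\}.
\]
Hence $\PP(A_B^+)\le2I^{-1}\sum_i\PP(u\in E_{B,i})$, up to a negligible error. For fixed $B$, the sets $E_{B,i}$ are disjoint. Each of them forces all maximizers of $g(w)$ to lie in $B'$, so a path belongs to at most $C$ of the sets $E_{B,i}$ in total. Thus $\sum_B\PP(A^+_B)\prec I^{-1}\PP(|G|\le4S)$, and \eqref{eq:anti} concludes the proof.
\end{proof}

\begin{lemme}\label{lem:final}
One has $\PP(|G|\le3S,\ \NN\not\subset\DD)\prec S^2$.
\end{lemme}

\begin{proof}
Let $E_t(\eta)$ be the set of paths $w$ such that $g(w)\le\eta$ up to time $t$ and $\max_xg(w(t,x))\ge-\eta$. By the regularity of $u$, the event in the statement implies $u\in E_T(4S)$ w.o.p. We first bound the probability of $E_t$ on average over $t$, and then remove the average.

Let $\rho=S^2N^\epsilon$. For $B\in\mathcal B_\rho$, let $A_B^\pm$ be the event that there is $(t,x)\in B$ such that $g(u)\le8S$ up to time $t$, and $g(u(t,x))\ge-8S$, with $u(t,x)$ near the upper, resp.\ lower, barrier. Apply Lemma~\ref{lem:local} with $\theta=\pm CS$, for $C$ large. On $A^\pm_B$, w.o.p., the function $g(u^{B,\theta})$ exceeds $9S$ at $(t,x)$, and stays below $9S$ outside $B'$ up to time $t$. It therefore first reaches the level $9S$ only at points of $B'$. A given path has this property for at most $C$ boxes, so $\sum_B\PP(A_B^\pm)\le C$. Consequently,
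\begin{equation}\label{eq:average}
\int_0^{T+1/2}\PP\bigl(u\in E_t(8S)\bigr)\,dt\le C\rho^2 .
\end{equation}

Now let $0\le h\le h_0=S^2N^{-\epsilon}$. Let $\hat u$ solve \eqref{eq:SPDE} from $u_0$ with the noise $W(h+\cdot)-W(h)$, so that $\hat u$ has the law of $u$. The mild formulation of $u(h)$ gives $|\langle p_t^x,u(h)-u_0\rangle|_q^2\le Cht^{-1/2}$. By \eqref{eq:gron},
\[
|u(t+h,x)-\hat u(t,x)|_q\le Ch^{1/2}t^{-1/4}.
\]
Hence, w.o.p., $|g(u(t+h,\cdot))-g(\hat u(t,\cdot))|\le S$ for all $t\ge N^{-\epsilon}$, while both processes stay away from the barriers at earlier times. So $\hat u\in E_T(4S)$ implies $u\in E_{T+h}(8S)$ w.o.p. Averaging over $h$ and using \eqref{eq:average}, we get $\PP(u\in E_T(4S))\le C\rho^2/h_0=CS^2N^{3\epsilon}$.
\end{proof}

\subsection{A local substitute for the projection}

Let $\kappa(x)=\chi_1(x/K)\sin x/(\pi x)$, where $\chi_1\in\mathcal C^\infty_c(-1,1)$ is fixed and $\chi_1(0)=1$. Then $\|\kappa\|_{L^1}\le C\log K$, and for every $q$,
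\[
|\hat\kappa(\omega)-\one_{|\omega|\le1}|\le C_q\bigl(1+K\bigl||\omega|-1\bigr|\bigr)^{-q}.
\]
In particular, $\int\kappa-1$ is negligible. The Fourier multiplier $d_j=\hat\kappa(j/N)-\one_{|j|\le N}$ satisfies $\sum_jd_j^2/(1+j^2)\le C/(NK)$. Applying it to each term of the mild formulation of $u$, we obtain
\begin{equation}\label{eq:kernel}
\|P_Nu-N\kappa(N\cdot)*u\|_\infty\prec(NK)^{-1/2},
\end{equation}
where the convolution is in space.

For $\phi\in\mathcal C(\overline Q_{2K})$, define
\[
\Upsilon(\phi)=\min\Bigl\{L,\Bigl(\int_{Q_K}e^\phi\Bigr)^{-1}\Bigr\},\qquad
\zeta(\phi)=\sup_{Q_K}\phi-\sup_{Q_K}(\kappa*\phi),
\]
the second quantity being truncated to $[-L,L]$. Both functionals are bounded by $L$ and have Lipschitz constants at most $CL$.

\subsection{The universal law}

Fix a probability density $k\in\mathcal C^\infty_c(-1,1)$. Set $k_S=S^{-1}k(\cdot/S)$ and $\zeta_N=N^{1/2}(G-H)$. By \eqref{eq:reg}, $\zeta_N\prec1$. By Lemma~\ref{lem:density},
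\begin{equation}\label{eq:kS}
\E[\Phi(u)k_S(G)]=\int k_S\Lambda_\Phi'=p_\Phi+O(S^{1/5}).
\end{equation}

\begin{propo}\label{prop:local}
Let $\delta=\gamma/2000$. There is a probability measure $\nu$ on $\R$, with finite mean $\beta>0$, that does not depend on $f,\sigma,u_0,a,b,T$ and has the following property. If $\Phi$ is bounded and Lipschitz for the uniform norm, and $F:\R\to\R$ is $1$-Lipschitz, then
\[
\bigl|\E\bigl[\Phi(u)k_S(G)\bigl(F(\zeta_N)-\nu(F)\bigr)\bigr]\bigr|\le CN^{-\delta}.
\]
\end{propo}

\begin{proof}
We may assume that $F(0)=0$. Call a background $m$ on $Q_R$ \emph{good} if $\mu_m$, with wall at height $L$, is defined and $\mathcal E(m)\le RL^2$. Choose a good background $m_0$, and let $\nu_n$ be the law of $\zeta$ under the probability measure proportional to $\Upsilon\,d\mu_{m_0}$. If there is no good background, let $\nu_n$ be the Dirac mass at $0$. In both cases, $\nu_n$ depends only on $n$. Set
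\[
F_n=F-\nu_n(F),\qquad\Psi=\Phi(u)k_S(G),
\]
and note that $|F_n|\le2L$ on $[-L,L]$. Steps 1 to 3 bound $\E[\Psi F_n(\zeta_N)]$.

\smallskip\noindent\emph{Step 1: the field seen from a point.}
Let $z\in\DD$. Apply Lemmas~\ref{lem:decomp} and~\ref{lem:lin} to the box $z+Q_r$, and denote the $\sigma$-field by $\mathcal G_z$. The process
\[
\bar u=\tilde u-\sigma(u(t_0,\cdot))X
\]
is $\mathcal G_z$-measurable, because $X$ vanishes at time $t_1$. It equals $\tilde u$ at $z$ and outside the box, and $\|\bar u-u\|_\infty\prec r^{1/2}$.

Write $z=(t_z,x_z)$. Let $a_z\in\{a,b\}$ be the barrier closest to $u(t_0,x_z)$, and let $\varsigma=1$ if $a_z=a$ and $\varsigma=-1$ otherwise. For $y\in Q_R$, set
\[
\phi_z(y)=\varsigma N^{1/2}\bigl(V(z+y/N)-V(z)\bigr),\qquad V(t,x)=\frac{\langle p^x_{t-t_0},u(t_0)\rangle}{\sigma(a_z)}+Z(t,x).
\]
By Lemma~\ref{lem:decomp} and scaling, the conditional law of $\phi_z$ given $\mathcal G_z$ is that of $m_z+X_R$, for a $\mathcal G_z$-measurable background $m_z$. Also, $\|\phi_z\|_\infty\prec R^{1/2}$.

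On $\{|g(u(z))|\le3S\}$, we have $\sigma(u(t_0,\cdot))=\sigma(a_z)+O_\prec(S)$ in the box, and $g$ is affine on the relevant range. Since $N^{1/2}(r+Sr^{1/2})$ is smaller than $1/K$ by a power of $N$, Lemma~\ref{lem:lin} shows that on this event, w.o.p.,
\begin{equation}\label{eq:zoom}
\sup_{y\in Q_R}\bigl|\phi_z(y)-\bigl(U(z+y/N)-U(z)\bigr)\bigr|\le1/K .
\end{equation}

Introduce the $\mathcal G_z$-measurable objects
\begin{gather*}
\Psi_z=\Phi(\bar u)\,k_S\bigl(g(\bar u(z))\bigr),\\
O_z=\bigl\{|g(\bar u(z))|\le2S,\ \ g(\bar u)\le g(\bar u(z))+\ell\text{ on }([0,T]\times\T)\setminus(z+Q_r)\bigr\},
\end{gather*}
and the event $A_z=O_z\cap\{\phi_z\le L\text{ on }Q_R\}$. By \eqref{eq:zoom} and Lemma~\ref{lem:lin}, w.o.p.,
\begin{equation}\label{eq:sandwich}
\{|G|\le3S/2,\ U(z)\ge-L/2\}\subset A_z\subset\{|G|\le3S,\ U(z)\ge-2L\}.
\end{equation}
We shall compare $\E[\Psi F_n(\zeta_N)]$ with
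\[
\mathcal I=N^3\int_\DD\E\bigl[\Psi_z\one_{A_z}\Upsilon(\phi_z)F_n(\zeta(\phi_z))\bigr]\,dz .
\]
The integrand is bounded by a power of $N$. By Fubini's theorem, events of negligible probability may therefore be discarded even when they depend on $z$.

\smallskip\noindent\emph{Step 2: the weights form a partition of unity.}
On $A_z$, the truncation in $\Upsilon(\phi_z)$ is inactive w.o.p., because $\phi_z\ge-1$ on $Q_{L^{-1/4}}$ by \eqref{eq:zoom} and the regularity of $u$. Hence, on $A_z$,
\begin{equation}\label{eq:omega}
N^3\Upsilon(\phi_z)=\bigl(1+O(1/K)\bigr)\,\omega(z),\qquad\omega(z)=e^{U(z)}\Big/\int_{z+Q_{K/N}}e^U .
\end{equation}
If $B\in\mathcal B_{K/(4N)}$ and $z\in B'$, then $B'\subset z+Q_{K/N}$. In particular $\int_{B\cap\DD}\omega\le1$, and so $\int_{\NN\cap\DD}\omega\le C+\TT$.

Let $\mathcal R=\{\TT=0,\ \NN\subset\DD\}$. We have $|\Psi|+|\Psi_z|\le C/S$. By \eqref{eq:sandwich}, \eqref{eq:omega} and Lemmas~\ref{lem:twin} and~\ref{lem:final}, the complement of $\mathcal R$ contributes
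\[
O_\prec\Bigl(\frac LS\,\E\bigl[(1+\TT)\one_{\mathcal R^c}\one_{|G|\le3S}\bigr]\Bigr)=O_\prec(L^2K^{-1/2})
\]
to each of $\mathcal I$ and $\E[\Psi F_n(\zeta_N)]$. On $\{|G|>3S/2\}$, both $\Psi$ and $\Psi_z\one_{A_z}$ vanish w.o.p.

It remains to consider $\mathcal R\cap\{|G|\le3S/2\}$. There, $\NN\subset z+Q_{K/N}$ for every $z\in\NN$. The integral of $e^U$ over $[0,T]\times\T$ is at least $N^{-4}$ w.o.p., while $e^{-L/2}$ is negligible. So the integrals of $\omega$ over $\{U\ge-L/2\}$ and over $\{U\ge-2L\}$ both equal $1$, up to negligible errors. By \eqref{eq:sandwich} and \eqref{eq:omega}, the weights $N^3\one_{A_z}\Upsilon(\phi_z)\,dz$ thus have total mass $1+O(1/K)$.

By \eqref{eq:reg}, the maximizers of $g(P_Nu)$ lie in $\NN$ w.o.p., as do those of $g(u)$. For $z\in\NN$, the estimates \eqref{eq:kernel} and \eqref{eq:zoom} therefore give
\[
\zeta(\phi_z)=\zeta_N+O_\prec(K^{-1/2}).
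\]
For such $z$, we also have $\Psi_z-\Psi\prec S^{-1}(r^{1/2}+\ell/S)$. Since $\PP(|G|\le3S)\prec S$, we conclude that
\begin{equation}\label{eq:step2}
\E[\Psi F_n(\zeta_N)]-\mathcal I\prec L^2K^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: conditioning.}
Let $\pi(m)=\PP(m+X_R\le L)$. Conditioning on $\mathcal G_z$ gives
\[
\mathcal I=N^3\int_\DD\E\bigl[\Psi_z\one_{O_z}\,\pi(m_z)\,\mu_{m_z}\bigl(\Upsilon F_n(\zeta)\bigr)\bigr]\,dz .
\]
If $m$ is not good, then the definition of $\mathcal E(m)$ implies
\[
\pi(m)\le2\,\E\bigl[\|m+X_R\|_\infty^2\one_{\|m+X_R\|^2_\infty>RL^2/2}\bigr].
\]
Since $\|\phi_z\|_\infty\prec R^{1/2}$, such backgrounds make a negligible contribution to $\mathcal I$.

The functional $\Upsilon F_n(\zeta)$ has Lipschitz constant at most $CL^2$, and it has mean zero under $\mu_{m_0}$. For good $m$, Proposition~\ref{prop:memory} therefore yields
\[
|\mu_m(\Upsilon F_n(\zeta))|\le CL^2(K/R)^{1/2+\gamma}R^{1/2}L\le CL^3K^{-4}.
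\]
Moreover, by \eqref{eq:sandwich}, \eqref{eq:anti} and Lemma~\ref{lem:twin},
\[
N^3\int_\DD\PP(A_z)\,dz\prec K^3\,\E\bigl[(1+\TT)\one_{|G|\le3S}\bigr]+S\prec K^3S .
\]
Hence $\mathcal I\prec L^3/K$. Since $L^2K^{-1/2}=K^{-3/10}$ and $K^{1/4}=n^\delta$, combining this with \eqref{eq:step2} gives
\begin{equation}\label{eq:step3}
\bigl|\E\bigl[\Psi\bigl(F(\zeta_N)-\nu_n(F)\bigr)\bigr]\bigr|\le Cn^{-\delta},\qquad n\le N\le2n,
\end{equation}
uniformly over $1$-Lipschitz functions $F$.

\smallskip\noindent\emph{Step 4: convergence of $\nu_n$.}
Consider the linear model $f=0$, $\sigma=1$, $u_0=0$, $b=-\infty$, $a=T=1$, with $\Phi=1$. By \eqref{eq:kS} and Lemma~\ref{lem:density}, $\E\Psi\to p_1>0$. For $N=2n$, the bound \eqref{eq:step3} holds for both $\nu_n$ and $\nu_{2n}$. The $1$-Wasserstein distance between these measures is thus $O(n^{-\delta})$. It follows that $\nu_n$ converges in this distance, at the same rate, to a measure $\nu$ with finite mean $\beta$. This measure is universal because the $\nu_n$ are, and \eqref{eq:step3} gives the stated estimate for every model.

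\smallskip\noindent\emph{Step 5: positivity of $\beta$.}
We stay with the linear model, in which $u^\perp=u-P_Nu$ is independent of $P_Nu$. Since $\E|k_S(H)-k_S(G)|\prec N^{-1/2}/S=N^{-1/16}$, the previous steps give
\begin{equation}\label{eq:betapos}
\E[k_S(H)\zeta_N]=\beta p_1+O(N^{-\delta}),\qquad\E[k_S(H)]\to p_1 .
\end{equation}
Let $(t,x)$ be a maximizer of $P_Nu$, chosen as a measurable function of $P_Nu$, and let $\rho=N^{-1-\delta}$. The spatial derivative of $P_Nu$ vanishes at $(t,x)$, so
\[
G-H\ge\max\{u^\perp(t,x),u^\perp(t,x+\rho)\}-\rho^2\|\partial_x^2P_Nu\|_\infty .
\]
Here $\|\partial^2_xP_Nu\|_\infty\prec N^{3/2}$. If $k_S(H)\ne0$, then $t\ge N^{-2}$ w.o.p. In that case the conditional variance of $u^\perp(t,x)-u^\perp(t,x+\rho)$, given $P_Nu$, is
\[
\frac1{2\pi}\sum_{|j|>N}\frac{(1-e^{-2j^2t})(1-\cos j\rho)}{j^2}\ge\rho/C .
\]
The conditional mean of the maximum above is then at least $\rho^{1/2}/C$. Hence
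\[
\E[k_S(H)\zeta_N]\ge N^{-\delta/2}/C-O_\prec(N^{-2\delta}).
\]
For large $N$, this is compatible with \eqref{eq:betapos} only if $\beta>0$.
\end{proof}

\section{Weak error for exit times}\label{sect:weak}

In this section, $\beta$, $\delta$ and $\nu$ are those of Proposition~\ref{prop:local}.

\subsection{The expansion}

\begin{theo}\label{theo:main}
Let Assumption~\ref{ass} hold, let $T\in(0,T_0]$ and $\beta'\in\R$, and let $\Phi$ be an admissible test function. For all $N\ge1$,
\[
\Bigl|\E\bigl[\Phi(u_N)\one_{\tau_N(\beta')>T}\bigr]-\E\bigl[\Phi(u)\one_{\tau>T}\bigr]-(\beta-\beta')\,p_\Phi\,N^{-1/2}\Bigr|\le CN^{-1/2-\delta}.
\]
The constant $C$ depends only on $f,\sigma,u_0,a,b,T_0,\beta'$ and on the bounds on $\Phi$ and its derivatives. The constants $\beta>0$ and $\delta>0$ are universal, and $p_1>0$ for every $T>0$.
\end{theo}

\begin{proof}
Let $s=-\beta'N^{-1/2}$, and write $G,H$ for $G(u),H(u)$. We use the coupling of Proposition~\ref{prop:rot}. By part (ii), and then by part (i) and \eqref{eq:anti},
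\[
\E\bigl[\Phi(u_N)\one_{G(u_N)<s}\bigr]=\E\bigl[\Phi(u)\one_{G(u_N)<s}\bigr]+O_\prec(N^{-1})=\E\bigl[\Phi(u)\one_{H<s}\bigr]+O_\prec(N^{-1}).
\]
The weak error is thus $\Delta(0)+O_\prec(N^{-1})$, where
\[
\Delta(\theta)=\E\bigl[\Phi(u)(\one_{H<s+\theta}-\one_{G<\theta})\bigr].
\]
Since $G-H\prec N^{-1/2}$, the bound \eqref{eq:anti} shows that the two indicators in $\Delta(0)$ differ with probability $O_\prec(N^{-1/2})$. Apply \eqref{eq:transl} with $\eta=S$ and $\lambda=N^{1/2}$. This gives $\Delta(\theta)-\Delta(0)\prec N^{-9/16}$ for $|\theta|\le S$. Averaging against $k_S$, we get
\[
\Delta(0)=\E\Bigl[\Phi(u)\int_{H-s}^Gk_S(\theta)\,d\theta\Bigr]+O_\prec(N^{-9/16}).
\]
The inner integral equals $k_S(G)(G-H+s)$, up to an error $O_\prec(N^{-1}S^{-2})$ that vanishes w.o.p.\ on $\{|G|>2S\}$. By \eqref{eq:anti}, the expectation of this error is $O_\prec(N^{-1}/S)=O_\prec(N^{-9/16})$. Therefore
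\[
\Delta(0)=N^{-1/2}\,\E\bigl[\Phi(u)k_S(G)(\zeta_N-\beta')\bigr]+O_\prec(N^{-9/16}).
\]
Proposition~\ref{prop:local}, with $F$ the identity, and \eqref{eq:kS} conclude the proof. The positivity of $p_1$ is part of Lemma~\ref{lem:density}.
\end{proof}

\subsection{The error on the maximum}

The next statement is the analogue of the theorem of Asmussen, Glynn and Pitman \cite{AGP}.

\begin{theo}\label{theo:law}
Let $f,\sigma,u_0$ be as in Assumption~\ref{ass}. Let $M$ and $M_N$ be the maxima of $u$ and $P_Nu$ over $[0,T]\times\T$. Then
\[
\bigl(u,\ N^{1/2}(M-M_N)/\sigma(M)\bigr)
\]
converges in distribution to $(u,\zeta_\infty)$, where $\zeta_\infty$ has law $\nu$ and is independent of $u$. If $\sigma$ is constant, the same holds with $M_N$ the maximum of the solution $u_N$ of \eqref{eq:Gal} driven by the same noise.
\end{theo}

\begin{proof}
Let $x_0$ be a maximizer of $u_0$. As $t\to0$, the variable $t^{-1/4}(u(t,x_0)-u_0(x_0))$ tends in law to a nondegenerate centred Gaussian. By Blumenthal's zero-one law, $M>\max u_0$ almost surely.

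Let $\Phi$ and $F$ be bounded and Lipschitz, and set
\[
Y_N=\Phi(u)\Bigl(F\bigl(N^{1/2}(M-M_N)/\sigma(M)\bigr)-\nu(F)\Bigr),\qquad k^a=\frac1{\sigma(a)}k_S\Bigl(\frac{M-a}{\sigma(a)}\Bigr).
\]
Take $b=-\infty$ and any $a>\max u_0$. Where $k^a\ne0$, we have $\sigma(M)=\sigma(a)+O(S)$. Proposition~\ref{prop:local} thus gives $\E[k^aY_N]\to0$. By Lemma~\ref{lem:density}, $\E k^a$ tends to the density of $M$ at $a$.

The integral of $k^a$ over $a>\max u_0$ is bounded and tends to $1$ almost surely. By Scheff\'e's lemma, $\E k^a$ therefore converges in $L^1(da)$. Since $|\E[k^aY_N]|\le C\,\E k^a$, we may integrate over $a$, and we obtain $\E Y_N\to0$. The last assertion follows from Proposition~\ref{prop:rot}(i).
\end{proof}

\subsection{Comments on Theorems~\ref{theo:main} and~\ref{theo:law}}\label{sect:comments}

Taking $\Phi=1$ and $\beta'=0$ in Theorem~\ref{theo:main} gives
\[
\PP(\tau_N>T)-\PP(\tau>T)\sim\beta p_1N^{-1/2}.
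\]
The Galerkin approximation thus overestimates survival probabilities, and its weak order for this observable is exactly the strong order $1/2$. Taking $\beta'=\beta$ gives
\[
\sup_{T\le T_0}\bigl|\PP(\tau_N(\beta)>T)-\PP(\tau>T)\bigr|\le CN^{-1/2-\delta}.
\]
The correction only involves the values of $\sigma$ at the barriers, and it does not change the cost of the scheme.

When $b>-\infty$ and $\beta'\ge0$, all the quantities in Theorem~\ref{theo:main} depend on $f$ and $\sigma$ only through their values on $[b,a]$. It then suffices to assume that they are $\mathcal C^2$ on $[b,a]$ and that $\sigma>0$ there. This covers the Allen--Cahn equation, and also the case $\sigma(u)=u$ with $b>0$.

We have no closed formula for $\beta$. Being universal, it is determined once and for all by the linear equation with additive noise, through \eqref{eq:betapos}. The exponent $\delta$ given by the proof is very small, and we do not know whether the corrected scheme has weak order $1$. We have not treated time discretizations or finite element methods. Proposition~\ref{prop:memory} does not refer to the scheme, and we expect these to satisfy similar expansions, each with its own constant.

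\end{document}
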